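\documentclass[10pt]{amsart}
\usepackage{amssymb, amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\g}{{\rm g}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cof}{\operatorname{cof}}
\renewcommand{\l}{\lambda}

\begin{document}

\title[Endpoint spectral cluster bounds]
{Endpoint $L^8$ bounds on spectral clusters\\
for Lipschitz metrics on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof, by integration by parts, of the
Koch-Smith-Tataru $L^p$ bounds for spectral clusters on a compact
surface with a Lipschitz metric. The proof also removes the
logarithmic loss for $6<p\le 8$, and so yields the optimal bound for
every $2\le p\le\infty$.
\end{abstract}

\maketitle

\section{Introduction}

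Let $M$ be a smooth closed surface with a smooth positive measure
$dm$, and let $\dv$ be the divergence with respect to $dm$. Suppose
that $\g$ is a positive definite quadratic form on $T^*M$, that $\rho$
is a positive function, and that both are Lipschitz. Then
$L^2(M,\rho\,dm)$ has an orthonormal basis $\{\phi_j\}$ of weak
solutions to
$$
\dv(\g\,d\phi_j)+\l_j^2\rho\,\phi_j=0\,,\qquad 0\le\l_j\to\infty\,.
$$
Our result concerns spectral clusters of unit width.

\begin{theorem}\label{t:main}
There is a constant $C$, depending only on $M$, $dm$, $\g$ and $\rho$,
such that for $\l\ge 1$ every function
$$
u=\sum_{\l\le\l_j\le\l+1}c_j\,\phi_j
$$
satisfies
\begin{equation}\label{largep}
\|u\|_{L^p(M)}\le C\,\l^{\frac12-\frac2p}\,\|u\|_{L^2(M)}\,,
\qquad 8\le p\le\infty\,,
\end{equation}
and
\begin{equation}\label{smallp}
\|u\|_{L^p(M)}\le C\,\l^{\frac23(\frac12-\frac1p)}\,\|u\|_{L^2(M)}\,,
\qquad 2\le p\le 8\,.
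\end{equation}
\end{theorem}

This contains the main theorem of Koch-Smith-Tataru \cite{KST}, which
gives \eqref{largep} for $p>8$ with a constant depending on $p$, and
\eqref{smallp} for $6\le p\le 8$ with an extra factor
$(\log\l)^\sigma$, where $\sigma=0$ at $p=6$ and $\sigma=\frac32$ at
$p=8$. That paper also has partial results in higher dimensions, which
we do not treat.

We briefly review the earlier work. For smooth coefficients the sharp
bounds are due to Sogge \cite{So}, and \eqref{largep} then holds for
all $p\ge 6$. Smith \cite{Sm1} showed that $C^{1,1}$ regularity is
enough for Sogge's bounds. Lipschitz regularity is not, and the
examples of Grieser \cite{Gr} and Smith-Sogge \cite{SmSo} show that
the exponent in \eqref{smallp} cannot be lowered. The cases
$2\le p\le 6$ and $p=\infty$ of Theorem \ref{t:main} were proved by
Smith \cite{Sm}, and non-sharp bounds in the remaining range were
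found in \cite{KST2}. For smooth surfaces with boundary, whose doubles
carry special Lipschitz metrics, Smith-Sogge \cite{SmSo2} obtained
\eqref{largep} and \eqref{smallp} without loss.

The proof in \cite{KST} regards one coordinate as time, and expands
$u$ in wave packets on time intervals of length $\l^{-1/3}$. The
packets are sorted by amplitude, lifespan and overlap. Strichartz and
bilinear estimates control a single interval, and weighted energy
estimates together with a counting argument limit the number of
intervals on which the packets can concentrate.

We keep the initial localization and the choice of a time variable
from \cite{Sm,KST}, and replace the rest by one estimate on the energy
density $e\approx v^2+\l^{-2}|\nabla v|^2$ of a localized piece $v$ of
$u$. If $\|u\|_{L^2}=1$, this estimate reads
\begin{equation}\label{key}
\|\nabla e\|_{L^2}\lesssim\l\,.
\end{equation}
Combined with the bound on the energy at fixed time, it gives the
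$L^8$ estimate by the fundamental theorem of calculus. To prove
\eqref{key} we show that, up to acceptable errors, the Dirichlet
integral of $e$ equals $8\l^2\int\det T$, where $T$ is the
stress-energy tensor of $v$. The divergence of $T$ involves only one
derivative of the metric, so it is bounded in $L^1$, and a div-curl
inequality then bounds $\int\det T$. No parametrix, dispersive
estimate, pseudodifferential calculus or earlier spectral cluster
bound is used.

The model for \eqref{key} is the interaction Morawetz inequality of
Colliander-Keel-Staffilani-Takaoka-Tao \cite{CKSTT}, in the one
dimensional form found by Planchon-Vega \cite{PV} and
Colliander-Grillakis-Tzirakis \cite{CGT}. That form bounds
$\partial_x|\psi|^2$ in $L^2_{t,x}$ for solutions $\psi$ of
Schr\"odinger equations; the related $L^8_{t,x}$ bound appears in
\cite{CHVZ}. Ifrim-Tataru \cite{IT} have used such identities with
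variable coefficients, for quasilinear flows. The div-curl inequality
is a known quantitative relative of the Murat-Tartar lemma; see
Wang-Zhou \cite[Lemma 2.1]{WZ}, where it is applied to bilinear
estimates for waves, and compare Serre \cite{Se} on determinants of
positive divergence free tensors. The function $e$ is familiar from
maximum principle arguments for membranes \cite{PS}. What we add is
the form of these ideas suited to the Helmholtz equation, and the
observation that for Lipschitz metrics it gives exactly the endpoint
bound.

Section \ref{sec:argument} deduces Theorem \ref{t:main} from two
propositions on $e$. The fixed time bounds, Proposition
\ref{p:energy}, are proved in section \ref{sec:energy}. The estimate
\eqref{key}, which is Proposition \ref{p:gradient}, is proved in
section \ref{sec:gradient}.


\section{The argument}\label{sec:argument}

By H\"older's inequality, Theorem \ref{t:main} follows from the
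trivial case $p=2$ and the cases $p=8$ and $p=\infty$. We derive these
from an estimate on the plane. Matrices are measured in the
Hilbert-Schmidt norm. Norms and integrals with no indicated domain are
over $\R^2$, with Lebesgue measure.

\begin{theorem}\label{t:local}
There is an absolute constant $0<c_0\le\frac12$ with the following
property. Let $a=(a^{ij})$ be a real symmetric Lipschitz matrix on
$\R^2$ with
\begin{equation}\label{acond}
\|a-I\|_{L^\infty}\le c_0\,,\qquad \|\nabla a\|_{L^\infty}\le K\,.
\end{equation}
For $\l\ge1$ set
$$
P=\sum_{i,j}a^{ij}\partial_i\partial_j+\l^2\,,\qquad
N(u)=\|u\|_{L^2}+\l^{-1}\|Pu\|_{L^2}\,.
$$
Then for all $u\in H^2(\R^2)$, with constants depending only on $K$,
\begin{equation}\label{local}
\|u\|_{L^8}\lesssim\l^{\frac14}N(u)\,,\qquad
\|u\|_{L^\infty}\lesssim\l^{\frac12}N(u)\,.
\end{equation}
\end{theorem}

{\bf Step 1:} {\em Passage to the plane.}
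We first check that Theorem \ref{t:local} implies Theorem
\ref{t:main}. An $H^1$ weak solution of a uniformly elliptic equation
in divergence form, with Lipschitz coefficients and right hand side in
$L^2$, belongs to $H^2_{\rm loc}$; see \cite[Theorem 8.8]{GT}. Thus a
spectral cluster $u$ lies in $H^2(M)$. Let
$Lu=\rho^{-1}\dv(\g\,du)$. Since
$\int_M\g(du,d\bar u)\,dm=\sum\l_j^2|c_j|^2$ and
$|\l_j^2-\l^2|\le3\l$, we have
\begin{equation}\label{cluster}
\|du\|_{L^2(M)}+\|(L+\l^2)u\|_{L^2(M)}\lesssim\l\,\|u\|_{L^2(M)}\,.
\end{equation}

In local coordinates $L$ is the sum of
$\sum\rho^{-1}\g^{ij}\partial_i\partial_j$ and a first order operator
with bounded coefficients. Given a point of $M$, we choose the
coordinates so that $\rho^{-1}\g=I$ there. Let $0\le\psi\le1$ be a
smooth cutoff equal to $1$ on a ball $B$ about the point. If its
support is small enough, then $a=I+\psi\,(\rho^{-1}\g-I)$ satisfies
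\eqref{acond} for some $K$. For $\varphi\in C_c^\infty(B)$,
$$
P(\varphi u)=\varphi\,(L+\l^2)u+O\bigl(|u|+|du|\bigr)\,,
$$
so $N(\varphi u)\lesssim\|u\|_{L^2(M)}$ by \eqref{cluster}. We apply
\eqref{local} to $\varphi u$, and sum over a finite partition of unity
subordinate to such balls.

\medskip

{\bf Step 2:} {\em Choice of a time variable.}
We now begin the proof of Theorem \ref{t:local}. We may assume that
$u$ is real and $N(u)\le1$. For any $w\in H^2$ we have
$\|\nabla^2w\|_{L^2}=\|\Delta w\|_{L^2}$, hence
\begin{equation}\label{perturb}
\|(\Delta+\l^2)w\|_{L^2}\le\|Pw\|_{L^2}+c_0\|\Delta w\|_{L^2}\,.
\end{equation}
Since $c_0\le\frac12$, taking $w=u$ gives
$\|\nabla^2u\|_{L^2}\lesssim\l^2$.

If $\chi\in C_c^\infty(\R^2)$, then $\chi(D/\l)$ is convolution with
$\l^2k(\l\,\cdot)$ for a Schwartz function $k$. The kernel of
$[a^{ij},\chi(D/\l)]$ at $(y,z)$ is at most
$K|y-z|\,\l^2|k(\l(y-z))|$ in absolute value, so this commutator has
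norm $O(\l^{-1})$ on $L^2$, as in Friedrichs' lemma. Applying it to
$\partial_i\partial_ju$, we find that
\begin{equation}\label{commute}
N\bigl(\chi(D/\l)u\bigr)\lesssim1\,.
\end{equation}

Denote the coordinates by $(t,x)$, and the dual variables by
$\zeta=(\tau,\xi)$. The two strips $\{|\xi|<\frac34\}$ and
$\{|\tau|<\frac34\}$ cover the unit circle. Fix real even functions
$\chi_1,\chi_2\in C_c^\infty(\R^2)$, supported in the first and second
strip respectively, whose sum is $1$ near the circle, and write
$$
u=\chi_1(D/\l)u+\chi_2(D/\l)u+w\,.
$$
All three terms are real, and $N(w)\lesssim1$ by \eqref{commute}. On
the support of $\widehat w$ we have
$\l^2+|\zeta|^2\le C_0\bigl|\l^2-|\zeta|^2\bigr|$, with an absolute
constant $C_0\ge1$. We take $c_0=(2C_0)^{-1}$. Then \eqref{perturb}
yields
$$
\|(\l^2-\Delta)w\|_{L^2}\le2C_0\|Pw\|_{L^2}\lesssim\l\,.
$$
The $L^2$ norm of $(\l^2+|\zeta|^2)^{-1}$ is $O(\l^{-1})$, so
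$\|\widehat w\|_{L^1}\lesssim1$. Thus $w$ has norm $O(1)$ in
$L^\infty$ as well as in $L^2$, and therefore in $L^8$.

The other two terms are exchanged by swapping $t$ and $x$, which
preserves \eqref{acond}. It remains to bound $v=\chi_1(D/\l)u$. This
function is smooth, with all derivatives in $L^2\cap L^\infty$, and
\begin{equation}\label{vbounds}
\|v\|_{L^2}+\l^{-1}\|\nabla v\|_{L^2}+\l^{-2}\|\nabla^2v\|_{L^2}
+\l^{-1}\|Pv\|_{L^2}\lesssim1\,.
\end{equation}
For each $t$, the Fourier transforms in $x$ of $v(t,\cdot)$ and
$\nabla v(t,\cdot)$ are supported in $|\xi|\le\frac34\l$.

\medskip

{\bf Step 3:} {\em A first order system.}
Completing the square, we write
$$
\sum_{i,j}a^{ij}\zeta_i\zeta_j=(\alpha\tau+\beta\xi)^2+(\gamma\xi)^2\,,
\qquad
\alpha=\sqrt{a^{11}}\,,\quad\beta=\frac{a^{12}}\alpha\,,\quad
\gamma=\frac{\sqrt{\det a}}\alpha\,.
$$
The eigenvalues of $a$ lie in $[\frac12,\frac32]$. So do $\alpha^2$
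and $\gamma^2$, since $\alpha^2$ is a diagonal entry of $a$ and
$\gamma^{-2}$ is one of $a^{-1}$. In particular $\alpha,\beta,\gamma$
are bounded and Lipschitz, with norms controlled by $K$. Set
$$
X_1=\alpha\,\partial_t+\beta\,\partial_x\,,\qquad
X_2=\gamma\,\partial_x\,,\qquad v_j=\l^{-1}X_jv\,,
$$
and define the energy density $e$ by
$$
s=v_1^2+v_2^2\,,\qquad e=v^2+s\approx v^2+\l^{-2}|\nabla v|^2\,.
$$
The functions $v,v_1,v_2$ are bounded, Lipschitz, and in $H^1$. They
satisfy, almost everywhere,
\begin{equation}\label{system}
X_jv=\l v_j\,,\qquad X_1v_1+X_2v_2+\l v=f_1\,,\qquad
X_1v_2-X_2v_1=f_2\,,
\end{equation}
where $f_1=\l^{-1}Pv+O(\l^{-1}|\nabla v|)$ and
$f_2=\l^{-1}[X_1,X_2]v=O(\l^{-1}|\nabla v|)$. With $f=|f_1|+|f_2|$,
it follows from \eqref{vbounds} that
\begin{equation}\label{basic}
\|e\|_{L^1}\lesssim1\,,\qquad\|f\|_{L^2}\lesssim1\,,\qquad
\|\nabla v_j\|_{L^2}\lesssim\l\,.
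\end{equation}

\medskip

{\bf Step 4:} {\em Bounds on the energy density.}
We need two facts about $e$. The first holds at fixed time.

\begin{proposition}\label{p:energy}
We have $\|e\|_{L^\infty_tL^1_x}\lesssim1$ and
$\|e\|_{L^\infty}\lesssim\l$.
\end{proposition}

The second is a space-time estimate.

\begin{proposition}\label{p:gradient}
We have $\|\nabla e\|_{L^2}\lesssim\l$.
\end{proposition}

Assume these for now. Since $v^2\le e$, Proposition \ref{p:energy}
gives $\|v\|_{L^\infty}\lesssim\l^{\frac12}$. For almost every $t$ the
function $e(t,\cdot)$ is Lipschitz and integrable, so it vanishes at
infinity, and
$$
\sup_x\,e(t,x)^{\frac32}\le\frac32\int_\R e^{\frac12}|\partial_xe|\,dx
\lesssim\|\partial_xe(t,\cdot)\|_{L^2(\R)}\,,
$$
by the Cauchy-Schwarz inequality and Proposition \ref{p:energy}.
Consequently
$$
\int v^8\le\int e^4\le
\|e\|_{L^\infty_tL^1_x}\int_\R\sup_x\,e(t,x)^3\,dt
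\lesssim\|\partial_xe\|_{L^2}^2\lesssim\l^2\,.
$$
Thus $\|v\|_{L^8}\lesssim\l^{\frac14}$, which proves Theorem
\ref{t:local}, and with it Theorem \ref{t:main}.\qed


\section{Fixed time bounds}\label{sec:energy}

In this section we derive two approximate conservation laws from
\eqref{system}, and use the first to prove Proposition \ref{p:energy}.
For a vector field $V=V^t\partial_t+V^x\partial_x$ we write
$\nabla\cdot V=\partial_tV^t+\partial_xV^x$.

The stress-energy tensor of $v$ is the $2\times2$ matrix
$$
T_{ij}=v_iv_j+\tfrac12(v^2-s)\,\delta_{ij}\,.
$$
Its entries are $O(e)$ and belong to $W^{1,1}(\R^2)$. By
\eqref{system},
$$
\sum_jX_jT_{ij}=v_i\Bigl(\l v+\sum_jX_jv_j\Bigr)
+\sum_jv_j\,(X_jv_i-X_iv_j)=O(e^{\frac12}f)\,.
$$
Let $\mu=(\alpha\gamma)^{-1}$, and introduce the $W^{1,1}$ vector
fields
\begin{equation}\label{Vdef}
V_i=\mu\,(T_{i1}X_1+T_{i2}X_2)\,,\qquad i=1,2\,.
\end{equation}
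Since $\nabla\cdot(\mu X_j)$ is bounded, \eqref{basic} gives
\begin{equation}\label{divV}
\|\nabla\cdot V_i\|_{L^1}\lesssim\|e^{\frac12}f+e\|_{L^1}\lesssim1\,.
\end{equation}

\medskip

\noindent{\bf Proof of Proposition \ref{p:energy}.}
Integrating $\nabla\cdot V_1$ over the half plane
$(-\infty,t)\times\R$, we see from \eqref{divV} that
$\int_\R V_1^t(t,x)\,dx\lesssim1$ for almost every $t$. As
$\gamma\le\frac54$,
$$
2V_1^t=\gamma^{-1}(v^2+v_1^2)-\gamma\,\l^{-2}(\partial_xv)^2
\ge\tfrac45\,(v^2+v_1^2)-\tfrac54\,\l^{-2}(\partial_xv)^2\,.
$$
The frequency support of $v(t,\cdot)$ and Plancherel's theorem give
\begin{equation}\label{planch}
\l^{-2}\int_\R(\partial_xv)^2\,dx\le\frac9{16}\int_\R v^2\,dx\,.
\end{equation}
Since $\frac54\cdot\frac9{16}<\frac45$, we conclude that
$\int_\R(v^2+v_1^2)\,dx\lesssim1$. Then $\int_\R v_2^2\,dx\lesssim1$
by \eqref{planch}, which proves the first bound. It follows that
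$v(t,\cdot)$ and $\l^{-1}\nabla v(t,\cdot)$ have norm $O(1)$ in
$L^2(\R)$. Their frequencies lie in $|\xi|\le\l$, so by Bernstein's
inequality they are pointwise $O(\l^{\frac12})$. This is the second
bound.\qed


\section{Gradient bounds}\label{sec:gradient}

Here we prove Proposition \ref{p:gradient}. The two conservation laws
enter through the following div-curl inequality, whose short proof is
included at the end of the section. We write
$\det(V,W)=V^tW^x-V^xW^t$.

\begin{lemma}\label{l:divcurl}
If $V$ and $W$ are real vector fields in $W^{1,1}(\R^2)$, then
$$
\Bigl|\,\int\det(V,W)\,\Bigr|\le
\|\nabla\cdot V\|_{L^1}\|W^t\|_{L^\infty_tL^1_x}
+\|\nabla\cdot W\|_{L^1}\|V^t\|_{L^\infty_tL^1_x}\,.
$$
\end{lemma}

We apply this to the fields \eqref{Vdef}. The eigenvalues of $T$ are
$\frac12e$ and $\frac12(v^2-s)$, and $\det(X_1,X_2)=\mu^{-1}$, so
$$
\det(V_1,V_2)=\mu\det T=\tfrac14\,\mu\,e\,(v^2-s)\,.
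$$
Since $|V_i|\lesssim e$, the lemma, \eqref{divV} and Proposition
\ref{p:energy} show that
\begin{equation}\label{detT}
\Bigl|\,\int\mu\,e\,(v^2-s)\,\Bigr|\lesssim1\,.
\end{equation}

\medskip

\noindent{\bf Proof of Proposition \ref{p:gradient}.}
For a function $F$, let $XF$ be the column vector with entries $X_1F$
and $X_2F$. Then
\begin{equation}\label{split}
\|\nabla e\|_{L^2}^2\approx\int\mu\,|Xe|^2
=\int\mu\,X(v^2)\cdot Xe+\int\mu\,Xs\cdot Xe\,.
\end{equation}
We show that both terms on the right are $O(\l^2)$.

For the first term, $X_j(v^2)=2\l vv_j$, so the integrand is
$2\l\,Z\cdot\nabla e$, where $Z=\mu\,v\,(v_1X_1+v_2X_2)$. By
\eqref{system},
$$
\nabla\cdot Z=\mu\sum_jX_j(vv_j)+O(e)
=\l\mu\,(s-v^2)+O(e^{\frac12}f+e)\,.
$$
Both $Z$ and $e$ are in $H^1$, so we may integrate by parts to get
$$
\int\mu\,X(v^2)\cdot Xe=2\l^2\int\mu\,e\,(v^2-s)
+O\bigl(\l\,\|e\|_{L^\infty}\|e^{\frac12}f+e\|_{L^1}\bigr)\,.
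$$
This is $O(\l^2)$ by \eqref{detT}, \eqref{basic} and Proposition
\ref{p:energy}.

For the second term, we start from
$\frac12X_je=\l vv_j+v_1X_jv_1+v_2X_jv_2$, and use \eqref{system} to
write
\begin{align*}
\tfrac12X_1e&=v_1\,(f_1-X_2v_2)+v_2\,(X_2v_1+f_2)\,,\\
\tfrac12X_2e&=v_1\,(X_1v_2-f_2)+v_2\,(f_1-X_1v_1)\,.
\end{align*}
In terms of
$$
\mathbf v=\begin{pmatrix}v_1\\v_2\end{pmatrix},\qquad
H=\begin{pmatrix}X_1v_1&X_1v_2\\X_2v_1&X_2v_2\end{pmatrix},\qquad
\cof H=\begin{pmatrix}X_2v_2&-X_2v_1\\-X_1v_2&X_1v_1\end{pmatrix},
$$
we thus have
$$
Xs=2H\mathbf v\,,\qquad Xe=-2(\cof H)\,\mathbf v+O(e^{\frac12}f)\,.
$$
Since $H^{\top}\cof H=(\det H)\,I$ and $|\mathbf v|^2=s\le e$,
\begin{equation}\label{null}
Xs\cdot Xe=-4s\det H+O\bigl(ef|H|\bigr)\,.
\end{equation}
Let $J(F,G)=\partial_tF\,\partial_xG-\partial_xF\,\partial_tG$. Then
$\int J(F,G)=0$ for $F,G\in C_c^\infty$, and by density for
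$F,G\in H^1$. Now $\mu\det H=J(v_1,v_2)$, so that
$$
3\mu\,s\det H=J(v_1^3,v_2)+J(v_1,v_2^3)\,.
$$
As $v_j\in H^1\cap L^\infty$, this has integral zero. Only the error
term in \eqref{null} remains, and
$$
\Bigl|\,\int\mu\,Xs\cdot Xe\,\Bigr|\lesssim
\|e\|_{L^\infty}\|f\|_{L^2}\|H\|_{L^2}\lesssim\l^2\,,
$$
by \eqref{basic} and Proposition \ref{p:energy}. The proposition now
follows from \eqref{split}.\qed

\bigskip

\noindent{\bf Proof of Lemma \ref{l:divcurl}.}
By the fundamental theorem of calculus, $W^{1,1}(\R^2)$ embeds in
$L^\infty_tL^1_x$ and in $L^1_tL^\infty_x$. Both sides of the
inequality are therefore continuous on $W^{1,1}$, and we may take
$V,W\in C_c^\infty$. Consider the interaction functional
$$
A(t)=\iint_{x<y}V^t(t,x)\,W^t(t,y)\,dx\,dy\,.
$$
Substituting $\partial_tV^t=\nabla\cdot V-\partial_xV^x$, and
likewise for $W$, we obtain
\begin{multline*}
A'(t)=\int_\R\det(V,W)(t,x)\,dx\\
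+\iint_{x<y}\Bigl((\nabla\cdot V)(t,x)\,W^t(t,y)
+V^t(t,x)\,(\nabla\cdot W)(t,y)\Bigr)\,dx\,dy\,.
\end{multline*}
Since $A$ has compact support, $\int_\R A'(t)\,dt=0$, and the lemma
follows on integrating in $t$.\qed


\end{document}
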